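\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\epsilon}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\defn}{\medskip\noindent\textbf{Definition.} }

\title{A Short Proof of Stronger Bounds for Weak Epsilon-Nets\\ in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A weak $\eps$-net for a finite set $P\subset\reals^d$ is a point set that meets every convex set containing at least $\eps|P|$ points of $P$. We give a short proof that, for all $d\ge 3$ and $\gamma>0$, there is always such a net of size $O(1/\eps^{\alpha_d+\gamma})$, where
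\[
\alpha_d=\big(d+\sqrt{d^2-2d}\big)/2 .
\]
For $d\ge5$ this is the bound that Rubin obtained in 2021. For $d=3$ and $d=4$ it lowers his exponents $2.558$ and $3.48$ to less than $2.367$ and $3.415$. Small changes to the proof give the exponent $7/3$ in $\reals^3$, and recover Rubin's exponent $3/2$ in the plane.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Background}

\paragraph{Weak $\eps$-nets.}
Let $P$ be a set of $n$ points in $\reals^d$. A set $N\subset\reals^d$ is a \emph{weak $\eps$-net} for $P$ if it meets every convex set that contains at least $\eps n$ points of $P$. Let $f_d(\eps)$ be the least number of points that suffices for every $P$. Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK} proved that this number is finite in every dimension, a fact on which the $(p,q)$-theorem of Alon and Kleitman \cite{AK} depends.

\paragraph{Bounds on weak $\eps$-nets.}
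The bound $f_2(\eps)=O(1/\eps^2)$ appears in \cite{ABFK}. Chazelle et al.\ \cite{CEGGSW} showed that $f_d(\eps)$ is at most $1/\eps^d$ up to a polylogarithmic factor, and Matou\v{s}ek and Wagner \cite{MW} found a simpler proof. Rubin was the first to lower the exponent. He reached $3/2$ in the plane \cite{RubinPlane}, and then \cite{Rubin} $2.558$ for $d=3$, $3.48$ for $d=4$, and $(d+\sqrt{d^2-2d})/2$ for $d\ge5$, each up to an arbitrarily small additive constant. We know of no later improvement or simplification of these results.

From below, Bukh, Matou\v{s}ek and Nivasch \cite{BMN} proved $f_d(\eps)=\Omega\big(\frac1\eps\log^{d-1}\frac1\eps\big)$. Recently Bhore, Browne and Zheng \cite{BBZ} proved $f_3(\eps)=\Omega(1/\eps^{3/2})$, and a lower bound with exponent $\sqrt{d/2}+O(1)$ in general.

\subsection{Our result}

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $\alpha_d:=\big(d+\sqrt{d^2-2d}\big)/2$. Then $f_d(\eps)=O\big(1/\eps^{\alpha_d+\gamma}\big)$ for every $\gamma>0$.
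\end{theorem}

Since $\alpha_3<2.367$, $\alpha_4<3.415$ and $\alpha_d<d-1/2$, this contains the main theorem of \cite{Rubin} in every dimension.

\paragraph{Proof overview.}
Call a tuple $(Q_0,\dots,Q_d)$ of subsets of $P$ \emph{punctured} if, seen from above, $Q_0$ lies inside every simplex that has one vertex in each of $Q_1,\dots,Q_d$. The proof has two independent halves.

The first half is a recursion with a constant number of subproblems. Every convex set that survives it has $\Omega(\eps n)$ points in each member of some punctured tuple from a list of constant length. The cost of this recursion can be made arbitrarily small. We can therefore repeat it inside each member, and obtain a \emph{tree} of nested punctured tuples of any constant depth.

The second half pierces the sets that have many points in every node of such a tree, and uses no recursion. Fix a vertical line surrounded by $d$ nodes, and describe a hyperplane by the number of points of each of these nodes that lie below it. A convex set then becomes a box in $\reals^d$, and sets whose boxes overlap meet on the line. The depth of the tree lets us choose the nodes so that the box is nearly as wide as a slab that encloses the set. Each of many short edges of the set then lies in a hyperplane close to the box, and double counting shows that few points hit all the boxes.

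\paragraph{Relation to earlier work.}
Several ideas come from Rubin \cite{RubinPlane,Rubin}: piercing along a few vertical lines, the distinction between punctured and hollow sets, short edges aligned by means of a strong net, and recursion on a partition of the projected points. So does the use of Theorems \ref{thm:cells} and \ref{thm:zone} against hollow sets, which is the source of the exponent $\alpha_d$. The use of centerpoints of representatives is due to Matou\v{s}ek and Wagner \cite{MW}. Lemma \ref{lem:decomp} adapts Matou\v{s}ek's proof of the partition theorem \cite{Mat}, including its test set and the reweighting of Chazelle and Welzl \cite{CW}. Describing a hyperplane by the amounts it cuts from $d$ well-separated sets is an idea found in B\'ar\'any, Hubard and Jer\'onimo \cite{BHJ}.

What we add is the tree, the argument with boxes, and the observation that hollow sets can be handled with constant parameters by halting Matou\v{s}ek's construction early. These replace the following parts of \cite{Rubin}: the second selection theorem and the line-selection theorem built on it, the restriction hypergraphs and their additional recurrence, the analysis of tight and loose simplices, and the construction of principal hyperplanes. No statement of \cite{RubinPlane,Rubin} is assumed.

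\subsection{Paper organization}

Section \ref{sec:prelim} collects notation and classical tools. Section \ref{sec:main} derives Theorem \ref{thm:main} from two statements, which are proved in Sections \ref{sec:tree} and \ref{sec:hollow}. Section \ref{sec:final} treats the refinements in dimensions $2$ and $3$.

\section{Geometric preliminaries}\label{sec:prelim}

\subsection{Basic notation}

\noindent\textbf{Piercing and splitting.}
A set $N$ \emph{pierces} a finite set $X$ if $N\cap\conv X\ne\emptyset$. A hyperplane \emph{splits} a set if the set has points in both of its open sides. The \emph{cells} of a family of hyperplanes are the open full-dimensional regions of its arrangement.

\medskip\noindent\textbf{Projections.}
We write $x^\perp$ for the projection of $x\in\reals^d$ to the first $d-1$ coordinates. A non-vertical hyperplane is identified with the affine function on $\reals^{d-1}$ whose graph it is. We say that $G\le G'$ \emph{over} a set $Q\subset\reals^d$ if $G(x^\perp)\le G'(x^\perp)$ for all $x\in Q$.

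\medskip\noindent\textbf{General position.}
We assume that any $d+1$ or fewer points of $P$ are affinely independent, and that so are the projections of any $d$ or fewer. This loses nothing. Approximate an arbitrary $P$ by such sets, take their nets inside their convex hulls, and pass to a convergent subsequence. The limit is a net for $P$.

\subsection{Nets, partitions and arrangements}

Besides the theorems of Helly and Carath\'eodory, we use four classical results. See \cite{Book} for background.

\begin{theorem}[Haussler and Welzl \cite{HW}]\label{thm:net}
Let $0<\delta\le1$. In a finite weighted set system of bounded VC-dimension, some $O\big(\frac1\delta\log\frac2\delta\big)$ elements meet every range that carries at least a $\delta$-fraction of the total weight.
\end{theorem}

We apply this to points, with simplices or intersections of two halfspaces as ranges. We also apply it to hyperplanes, where a range consists of those that split a given pair of points.

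\begin{theorem}[Matou\v{s}ek \cite{Mat}]\label{thm:partition}
Let $Q$ be a finite set in general position in $\reals^e$, $e\ge2$, and let $p$ be an integer with $e+1\le p\le|Q|$. Then $Q$ has a partition into parts of size at least $p$ and less than $2p$, and each part lies in a closed $e$-dimensional polytope with $O(1)$ vertices, called its \emph{container}, so that every hyperplane meets the containers of $O\big((|Q|/p)^{1-1/e}\big)$ parts.\footnote{In \cite{Mat} the containers are relatively open, possibly unbounded simplices. General position makes them full-dimensional. Clipping them to a large box and shrinking them slightly gives the form stated here.}
\end{theorem}

\begin{theorem}[Aronov, Matou\v{s}ek and Sharir \cite{AMS}]\label{thm:cells}
Any $M$ cells in an arrangement of $r\ge2$ hyperplanes in $\reals^d$ have $O\big(M^{1/2}r^{d/2}\log^{(\lfloor d/2\rfloor-1)/2}r\big)$ faces in total.
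\end{theorem}

\begin{theorem}[Aronov, Pellegrini and Sharir \cite{APS}]\label{thm:zone}
The boundary of a convex set in $\reals^e$ meets $O(r^{e-1}\log r)$ cells of an arrangement of $r\ge2$ hyperplanes.
\end{theorem}

We also need a standard way to replace a hyperplane by hyperplanes spanned by given points.

\begin{lemma}\label{lem:extreme}
Let $S$ be a finite set that affinely spans $\reals^e$, and let $h$ be a nonzero affine function. Then $h$ is a sum of at most $e+1$ nonzero affine functions $g$, each of which vanishes at $e$ affinely independent points of $S$ and satisfies, for all $x\in S$,
\[
h(x)\ge0\ \Rightarrow\ g(x)\ge0,\qquad h(x)\le0\ \Rightarrow\ g(x)\le0 .
\]
\end{lemma}

\begin{proof}
These sign conditions define a polyhedral cone in the $(e+1)$-dimensional space of affine functions. The cone contains $h$, and it is pointed because $S$ spans. By Carath\'eodory's theorem, $h$ is a sum of at most $e+1$ vectors on extreme rays. On an extreme ray, $e$ independent constraints are tight.
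\end{proof}

\subsection{Punctured tuples and trees}

\defn A tuple $(Q_0,\dots,Q_d)$ of nonempty subsets of $P$ is \emph{punctured} if $x_0^\perp$ lies in the interior of $\conv(x_1^\perp,\dots,x_d^\perp)$ for every choice of $x_i\in Q_i$, $0\le i\le d$.

\begin{observation}\label{obs:surround}
Let $(Q_0,\dots,Q_d)$ be punctured, and let $G,G'$ be non-vertical hyperplanes. If $G\le G'$ over some point of $Q_0$, then $G\le G'$ over all of $Q_i$ for some $1\le i\le d$. The same holds with strict inequalities.
\end{observation}

Indeed, otherwise we could pick in each of $Q_1,\dots,Q_d$ a point over which the inequality fails. It would then fail over their convex hull.

\defn A \emph{punctured tree of depth $L$ on $P$} is a family of \emph{nodes} $Q_w$, indexed by the words $w$ of length at most $L$ over $\{0,\dots,d\}$. Its root is $Q_\emptyset=P$, and for each $w$ of length less than $L$, the tuple $(Q_{w0},\dots,Q_{wd})$ is a punctured tuple of subsets of $Q_w$. A set $X\subseteq P$ \emph{$k$-fills} a tuple or a tree if it has at least $k$ points in each member.

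\subsection{The recursive framework}

Fix $d\ge3$ and $\alpha>\alpha_d$. The number $\alpha_d$ is the larger root of $2x^2-2dx+d$. At $x=d-1+1/d$ this polynomial equals $(2-d(d-2)^2)/d^2<0$. Hence
\begin{equation}\label{eq:alpha}
2\alpha^2-2d\alpha+d>0\qquad\text{and}\qquad \alpha>d-1+1/d .
\end{equation}

For a finite set $Q$ and a real $k>0$, let $\nu(Q,k)$ be the least size of a set that pierces every $X\subseteq Q$ with $|X|\ge k$. Let $F(P)$ be the maximum of $\nu(Q,k)\,(k/|Q|)^\alpha$ over all $Q\subseteq P$ and all integers $1\le k\le|Q|$. Then $F(P)$ is finite, $F(Q)\le F(P)$ for $Q\subseteq P$, and
\begin{equation}\label{eq:F}
\nu(Q,k)\le F(P)\,(|Q|/k)^\alpha\qquad\text{for all $Q\subseteq P$ and all real $k>0$.}
\end{equation}
To prove Theorem \ref{thm:main}, it suffices to bound $F(P)$ in terms of $d$ and $\alpha$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The two halves of the argument are the following statements. In both, $P$ is a set of $n$ points in general position in $\reals^d$.

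\begin{theorem}\label{thm:tree}
For every $\gamma>0$ there is an integer $L$ such that, for every punctured tree of depth $L$ on $P$ and every $0<k\le n$, the sets that $k$-fill the tree can be pierced by $O\big((n/k)^{d-1+1/d+\gamma}\big)$ points. Both $L$ and the implicit constant depend only on $d$ and $\gamma$.
\end{theorem}

\begin{theorem}\label{thm:hollow}
For every $\eta>0$ there is a constant $C=C(d,\alpha,\eta)\ge1$ with the following property. For every $P$ and $k>0$ there are a set $N$ of at most $\eta F(P)(n/k)^\alpha+C$ points, and a list of at most $C$ punctured tuples, such that every $X\subseteq P$ with $|X|\ge k$ is pierced by $N$ or $(k/C)$-fills a tuple on the list.
\end{theorem}

Since $\eta$ is arbitrary, the second theorem can be iterated.

\begin{corollary}\label{cor:trees}
For every $L\ge1$, Theorem \ref{thm:hollow} holds with punctured trees of depth $L$ on $P$ in place of punctured tuples, and with $C$ depending also on $L$.
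\end{corollary}

\begin{proof}
The case $L=1$ is the theorem. For $L>1$, apply the theorem with $\eta/2$, and let $C_1$ be its constant. To each member $Q$ of each listed tuple, apply the statement for depth $L-1$, with $k/C_1$ in place of $k$ and with $\eta':=\eta/\big(2(d+1)C_1^{1+\alpha}\big)$. Let $C_2$ be its constant. The union $N$ of all these nets has size at most
\[
\tfrac{\eta}{2}F(P)(n/k)^\alpha+C_1+(d+1)C_1\big(\eta'F(P)(C_1n/k)^\alpha+C_2\big)=\eta F(P)(n/k)^\alpha+O(1).
\]
List the trees obtained from a listed tuple by attaching to each member one of the trees listed for it. There are at most $C_1C_2^{d+1}$ of them. If $|X|\ge k$ and $N$ does not pierce $X$, then $X$ $(k/C_1)$-fills a listed tuple. For each member $Q$ of this tuple, $X\cap Q$ is not pierced either, so it $(k/(C_1C_2))$-fills a tree listed for $Q$.
\end{proof}

\noindent\textbf{Solving the recurrence.}
Take $L$ from Theorem \ref{thm:tree} with $\gamma=\alpha-(d-1+1/d)$, which is positive by \eqref{eq:alpha}. Let $Q\subseteq P$ and $1\le k\le|Q|$. Apply Corollary \ref{cor:trees} to $Q$ with $\eta=1/2$, and then Theorem \ref{thm:tree} to each listed tree, with $k/C$ in place of $k$. This gives
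\[
\nu(Q,k)\le\tfrac12F(P)(|Q|/k)^\alpha+C+C\cdot O\big((C|Q|/k)^\alpha\big)\le\big(\tfrac12F(P)+C'\big)(|Q|/k)^\alpha,
\]
where $C'$ depends only on $d$ and $\alpha$. Hence $F(P)\le\frac12F(P)+C'$, so $F(P)\le2C'$. By \eqref{eq:F} we get $f_d(\eps)\le2C'/\eps^\alpha$. \qed

\section{Piercing the punctured sets -- proof of Theorem \ref{thm:tree}}\label{sec:tree}

\noindent\textbf{Setup.}
Put $\eps:=k/n$. In this section $\tilde O(\cdot)$ hides powers of $\log(2/\eps)$. Fix an integer $J>d/\gamma$, and set
\[
L:=2J+1,\qquad \Lambda:=\eps^{-1/J}.
\]
We may assume that $n\ge(d+1)/\eps^{d-1}$, since otherwise $P$ itself is a small enough net. Throughout, $X$ denotes a set that $k$-fills the given tree.

\defn A \emph{sandwich} of $X$ is a pair $(G^-,G^+)$ of non-vertical hyperplanes such that $X$ lies in the \emph{slab} $\{x: G^-(x^\perp)\le x_d\le G^+(x^\perp)\}$. The \emph{thickness} $\theta_w$ of $X$ at the node $Q_w$ is the least number of points of $Q_w$ in such a slab. Thus $k\le\theta_w\le n$.

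\medskip
For each $X$, fix a simplex $\tau$ with one vertex in each of $X\cap Q_1,\dots,X\cap Q_d$, and let $H$ be the hyperplane it spans. We have $\tau\subseteq\conv X$, and $Q_0^\perp$ lies in the interior of $\tau^\perp$. So $H$ is non-vertical, it avoids $Q_0$ by general position, and
\begin{equation}\label{eq:H}
G^-\le H\le G^+\ \text{ over $Q_0$, for every sandwich $(G^-,G^+)$ of $X$.}
\end{equation}

\subsection{Step 1: Choosing a node}

\begin{lemma}\label{lem:node}
There is a word $w$ of length at most $L-2$, beginning with $0$, such that $\theta_{wij}\ge\theta_w/\Lambda$ for all $0\le i,j\le d$.
\end{lemma}

\begin{proof}
Start at $w=0$. As long as the inequality fails for some $i,j$, replace $w$ by $wij$. After $J$ such moves the thickness would be below $n/\Lambda^J=k$. So we stop after at most $J-1$ moves.
\end{proof}

Assign to $X$ such a word $w$, and a sandwich $(G^-,G^+)$ that attains $\theta_w$. Also assign to it the number $\beta\in\{\eps,2\eps,4\eps,\dots\}$ with $\beta n\le\theta_w<2\beta n$, and note that $\eps\le\beta\le1$. There are $O(\log(2/\eps))$ possible pairs $(w,\beta)$. We fix one of them, and consider only the sets $X$ to which it is assigned.

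\subsection{Step 2: Short edges}

Let
\[
r:=\min\big\{1/\beta,\ 1/\eps^{1-1/d}\big\}\qquad\text{and}\qquad p:=\lceil n/r^d\rceil\ge d+1 .
\]
Partition $Q_{w0}$ by Theorem \ref{thm:partition} with this $p$, or keep it as a single part if $|Q_{w0}|<p$. A \emph{short edge} is an ordered pair of points, possibly equal, from the same part. There are at most $2pn=O(n^2/r^d)$ short edges.

Suppose that a part meets $X$. Then its container meets $G^-$ or $G^+$, or else it lies inside their slab. The first happens for $O(r^{d-1})$ parts. The second happens for at most $2\beta n/p\le2r^{d-1}$ parts, because the slab holds fewer than $2\beta n$ points of $Q_w$. So $X$ meets at most $m$ parts, where $m=O(r^{d-1})$ does not depend on $X$.

By Theorem \ref{thm:net}, there is a set $N_0$ that meets every simplex containing at least $k/(8m)$ points of $P$, with
\begin{equation}\label{eq:N0}
|N_0|=\tilde O\big(r^{d-1}/\eps\big)=\tilde O\big(1/\eps^{d-1+1/d}\big).
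\end{equation}

\begin{lemma}\label{lem:edges}
Suppose that $N_0$ does not pierce $X$. Then, for some $1\le i\le d$, there are at least $k^2/(8dm)$ short edges $(x,y)$ with $x\ne y$, each of which lies in some non-vertical hyperplane $T$ with $G^-\le T\le G^+$ over $Q_{wi}$.
\end{lemma}

\begin{proof}
By symmetry, assume that the set $Y$ of the points of $X\cap Q_{w0}$ above $H$ has size at least $k/2$. By the Cauchy--Schwarz inequality, $Y$ spans at least $|Y|^2/m$ short edges $(x,y)$. Discard those for which $y\in\conv(\tau\cup\{x\})$ or $x\in\conv(\tau\cup\{y\})$; this includes those with $x=y$. These simplices lie in $\conv X$, so each holds fewer than $k/(8m)$ points of $P$. We therefore discard at most $2|Y|k/(8m)\le|Y|^2/(2m)$ edges, and at least $k^2/(8m)$ remain.

Let $(x,y)$ be a remaining edge. Its line misses $\tau$. Indeed, both $x$ and $y$ are above $H$, so if the line met $\tau$ at a point $z$, one of them would lie between $z$ and the other. Hence some hyperplane $T$ contains this line and misses $\tau$. Since $\tau$ has a point vertically below $x$, the hyperplane $T$ is non-vertical and passes above $\tau$. With \eqref{eq:H}, this gives $G^-\le H\le T$ over $Q_0\supseteq Q_w$.

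On the other hand, $T\le G^+$ over $x$, because $x\in T\cap X$. As $x\in Q_{w0}$, Observation \ref{obs:surround} gives $T\le G^+$ over $Q_{wi}$ for some $1\le i\le d$. Take the most frequent index $i$.
\end{proof}

Assign such an index $i$ to each set $X$ not pierced by $N_0$. We now fix $i$ as well.

\subsection{Step 3: Boxes}

Let $\ell$ be the vertical line through a fixed point of $Q_{wi0}$. For a non-vertical hyperplane $G$ and $1\le j\le d$, let $u_j(G)$ be the number of points of $Q_{wij}$ on or below $G$, and let $u_j^\circ(G)$ be the number strictly below $G$. Put $u(G):=(u_1(G),\dots,u_d(G))$. Distances between such vectors are measured in the maximum norm.

\defn The line $\ell$ meets $\tau$, so $I(X):=\ell\cap\conv X$ is a nonempty closed segment. Let $G_\ell^-$ and $G_\ell^+$ be non-vertical hyperplanes that support the polytope $\conv X$ from below at the lowest point of $I(X)$, and from above at its highest point. The \emph{box} of $X$ is the product of the open intervals
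\[
\big(u_j^\circ(G_\ell^-),\ u_j(G_\ell^+)\big),\qquad 1\le j\le d .
\]

\begin{lemma}\label{lem:box}
\begin{enumerate}
\item[(a)] If the boxes of $X$ and $X'$ intersect, then so do $I(X)$ and $I(X')$.
\item[(b)] The closure of the box of $X$ contains $u(H)$, and all its sides have length at least $\beta n/\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $I(X)$ lies strictly below $I(X')$. Let $G$ be the upper hyperplane chosen for $X$, and $G'$ the lower one chosen for $X'$. Then $G<G'$ over a point of $Q_{wi0}$. By Observation \ref{obs:surround}, $G<G'$ over all of $Q_{wij}$ for some $1\le j\le d$. Hence $u_j(G)\le u_j^\circ(G')$, and the boxes are disjoint.

(b) The pair $(G_\ell^-,G_\ell^+)$ is a sandwich of $X$, so \eqref{eq:H} gives $u_j^\circ(G_\ell^-)\le u_j(H)\le u_j(G_\ell^+)$. The length of the $j$-th side is the number of points of $Q_{wij}$ in the slab of this sandwich. It is at least $\theta_{wij}\ge\beta n/\Lambda$, by Lemma \ref{lem:node}.
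\end{proof}

Consider the grid $\frac{\beta n}{2\Lambda}\mathbb Z^d$. By part (b), the box of $X$ contains a grid point $z(X)$ within distance $\beta n$ of $u(H)$. By part (a), the sets $X$ with the same point $z(X)$ have pairwise intersecting segments $I(X)$, so \emph{a single point of $\ell$ pierces them all}. It remains to count the points $z(X)$.

\defn A grid point $z$ is \emph{close} to a short edge $(x,y)$ with $x\ne y$ if $z$ is within distance $3\beta n$ of $u(T)$, for some non-vertical hyperplane $T$ through $x$ and $y$.

\medskip
Let $T$ be a hyperplane from Lemma \ref{lem:edges}. Over $Q_{wi}$, both $T$ and $H$ lie between $G^-$ and $G^+$. So a point of $Q_{wij}$ that is counted by exactly one of $u_j(T)$ and $u_j(H)$ lies in the slab of $(G^-,G^+)$. It follows that $u(T)$ is within distance $2\beta n$ of $u(H)$. Hence $z(X)$ is close to at least $k^2/(8dm)$ short edges.

\begin{lemma}\label{lem:close}
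Each short edge $(x,y)$ with $x\ne y$ is close to $\tilde O(\Lambda^d/\beta^{d-2})$ grid points.
\end{lemma}

\begin{proof}
Consider the ranges formed by the points above one non-vertical hyperplane and on or below another. By Theorem \ref{thm:net}, some set $S\subseteq P$ of size $\tilde O(1/\beta)$ meets every such range that has at least $\beta n$ points of $P$.

The non-vertical hyperplanes through $x$ and $y$ form an affine space of dimension $d-2$. The side on which a given point of $S$ lies is the sign of an affine function on this space. So these hyperplanes fall into $O(|S|^{d-2})$ classes according to the sides of the points of $S$. If $T$ and $T'$ are in the same class, then $u(T)$ and $u(T')$ are within distance $\beta n$, by the choice of $S$. The grid points close to $(x,y)$ therefore lie in $O(|S|^{d-2})$ cubes of side $8\beta n$. Each cube contains $O(\Lambda^d)$ grid points.
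\end{proof}

\subsection{Wrap-up for the punctured sets}

By double counting, the number of distinct points $z(X)$ is at most
\begin{equation}\label{eq:count}
\frac{O(n^2/r^d)\cdot\tilde O(\Lambda^d/\beta^{d-2})}{k^2/(8dm)}=\tilde O\left(\frac{\Lambda^d}{\eps^2\beta^{d-2}\,r}\right).
\end{equation}
Recall that $\beta\ge\eps$ and $d\ge3$. If $r=1/\beta$, then $\eps^2\beta^{d-2}r\ge\eps^{d-1}$. If $r=1/\eps^{1-1/d}$, then $\eps^2\beta^{d-2}r\ge\eps^{d-1+1/d}$. Add \eqref{eq:N0} and \eqref{eq:count} over the $O(\log(2/\eps))$ choices of $(w,\beta,i)$. We obtain a set of $\tilde O\big(\Lambda^d/\eps^{d-1+1/d}\big)$ points that pierces every $X$. Since $\Lambda^d=\eps^{-d/J}$ and $d/J<\gamma$, Theorem \ref{thm:tree} follows. \qed

\section{Piercing the hollow sets -- proof of Theorem \ref{thm:hollow}}\label{sec:hollow}

\noindent\textbf{Setup.}
The first inequality in \eqref{eq:alpha} can be written as $(2\alpha-d)(\alpha-1)>(d-2)\alpha$. So we can fix exponents $a$ and $b$ with
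\begin{equation}\label{eq:ab}
a<\alpha,\qquad \frac{(d-2)\alpha}{\alpha-1}<b<2a-d .
\end{equation}
In particular $a>1$. We use two large integers $r$ and $s$. First $r$ is chosen in terms of $d,\alpha,\eta$, and then $s$ is chosen in terms of $r$. Implicit constants do not depend on $r$ or $s$, and $\tilde O(\cdot)$ now hides powers of $\log r$.

We may assume that $n\ge r^a+ds$, since otherwise we take $N=P$. After rounding $k$ up and passing to subsets, we may also assume that $k$ is an integer and that the sets $X$ have exactly $k$ points.

\subsection{Decomposing the point set}

We run the greedy construction of a simplicial partition with unusually large parts. When it gets stuck, most of the leftover points are thinly spread over the cells of one arrangement.

\begin{lemma}\label{lem:decomp}
There is a partition $P=A\uplus E\uplus B_1\uplus\dots\uplus B_t$, with $t\le r^a$, such that:
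\begin{enumerate}
\item[(i)] for some family $\R$ of at most $r$ hyperplanes avoiding $P$, every cell of $\R$ contains at most $n/r^b$ points of $A$;
\item[(ii)] $|E|=\tilde O\big(r^{(b+d)/2-a}\big)\cdot n$;
\item[(iii)] $|B_i|=\lceil n/r^a\rceil$ for all $i$, and every hyperplane avoiding $P$ splits at most $\kappa$ of the sets $B_i$, where $\kappa=O(r^{a-1}\log r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Test hyperplanes.}
By Theorem \ref{thm:net}, choose $S\subseteq P$, with $d+1\le|S|=\tilde O(r^a)$, that meets every simplex containing at least $n/r^a$ points of $P$. Replace each hyperplane spanned by $S$ with two very close parallel copies, one on each side. Perturb the copies into general position without moving them across any point of $P$. Call the resulting family $\T$. It avoids $P$, and $|\T|=r^{O(1)}$. It has the following property.
\begin{quote}
$(*)$ For every hyperplane $h$ avoiding $P$ there are at most $2(d+1)$ members of $\T$ such that any subset of $P$ which meets $S$ and is split by $h$ is split by one of them.
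\end{quote}
To see this, write $h=\sum g_j$ as in Lemma \ref{lem:extreme}, and take both copies of each hyperplane $g_j=0$. A subset as in $(*)$ contains points $x\in S$ and $y$ on opposite sides of $h$, say with $h(x)>0>h(y)$. Then $g_j(x)\ge0>g_j(y)$ for some $j$. So the copy on the negative side of $g_j=0$ separates $x$ from $y$.

\medskip\noindent\emph{The greedy construction.}
Enclose $P$ in a large generic simplex. Initially all points of $P$ are unassigned, and all members of $\T$ have weight $1$. Each round goes as follows.

By Theorem \ref{thm:net}, choose $\R\subseteq\T$, with $|\R|\le r$, so that any pair of points of $\reals^d$ not split by a member of $\R$ is split by only an $O(\frac{\log r}{r})$-fraction of the weight of $\T$. Clip the cells of $\R$ to the enclosing simplex, and take the bottom-vertex triangulation of each \cite[Section 6.5]{Book}. It uses only vertices of the clipped cell. It has at most $d!$ simplices per vertex, because the clipped cell is a simple polytope. A hyperplane that splits one of these closed simplices splits a pair of its vertices. So each simplex is split by an $O(\frac{\log r}{r})$-fraction of the weight.

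If some simplex contains at least $n/r^a$ unassigned points, call it $\sigma_i$, where $i$ is the number of the round. Assign $\lceil n/r^a\rceil$ of these points to $B_i$, and double the weight of every member of $\T$ that splits $\sigma_i$. If there is no such simplex, stop.

\medskip\noindent\emph{Analysis.}
There are $t\le r^a$ successful rounds, so the final total weight is at most $|\T|\big(1+O(\frac{\log r}{r})\big)^{r^a}$. Taking logarithms, each member of $\T$ splits $O(r^{a-1}\log r)$ of the simplices $\sigma_i$. Every set $P\cap\sigma_i$ meets $S$ and contains $B_i$, so $(*)$ gives (iii).

Let $\R$ be the family chosen in the last round. Let $E$ consist of the unassigned points in those cells of $\R$ that have more than $n/r^b$ of them, and let $A$ consist of the other unassigned points. Then (i) holds. Fewer than $r^b$ cells contribute to $E$. By Theorem \ref{thm:cells}, applied to $\R$ together with the $d+1$ facet hyperplanes of the enclosing simplex, these cells are triangulated into $\tilde O(r^{(b+d)/2})$ simplices. Each simplex has fewer than $n/r^a$ unassigned points, which gives (ii).
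\end{proof}

\subsection{The net $N$}

Apply Theorem \ref{thm:partition} to $P^\perp\subset\reals^{d-1}$ with $p=\lceil n/s\rceil$. This partitions $P$ into at most $s$ \emph{columns} $V_j$, each with at most $4n/s$ points. For $x\in P$, let $V(x)$ be its column, and let $\Delta(x)\subset\reals^{d-1}$ be the container of that column. Our list consists of all punctured tuples of columns, of which there are at most $s^{d+1}$. Put
\[
c:=\frac1{4(d+1)},\qquad m:=\lceil r^{d-2}\log^2r\rceil .
\]

\noindent\textbf{The recursive part.}
For each set $Q$ in the table, with its threshold $k_Q$, we add to $N$ a smallest set that pierces all subsets of $Q$ of size at least $k_Q$. The last column bounds the total number of points added for each row, in units of $F(P)(n/k)^\alpha$. It follows from \eqref{eq:F} and Lemma \ref{lem:decomp}; in the third row we use $\sum_\Gamma|A\cap\Gamma|^\alpha\le n\,(n/r^b)^{\alpha-1}$.
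\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{l|l|l}
Q & k_Q & \text{total size}\\ \hline
E & ck & \tilde O\big(r^{((b+d)/2-a)\alpha}\big)\\
B_i & ck/\kappa & \tilde O\big(r^{a-\alpha}\big)\\
A\cap\Gamma,\ \text{for a cell $\Gamma$ of $\R$} & ck/m & \tilde O\big(r^{(d-2)\alpha-b(\alpha-1)}\big)\\
V_j & k/\big(s^{1-1/(d-1)}\log s\big) & O\big(s^{1-\alpha/(d-1)}\log^\alpha s\big)
\end{array}
\]
All four exponents are negative, by \eqref{eq:ab} and because $\alpha>d-1$. So for large $r$ and $s$ we have added at most $\eta F(P)(n/k)^\alpha$ points.

\medskip\noindent\textbf{The constant part.}
The sets in the first three rows partition $P$, and so do the columns. Choose a representative in each class of the common refinement of these two partitions. Let $\rho(x)$ be the representative of the class of $x$, and let $Z$ be the set of all representatives. For every family of subsets of $Z$ whose convex hulls have a common point, add one such point to $N$. The number of points added is bounded in terms of $d$, $r$ and $s$.

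\subsection{The analysis}

Let $X\subseteq P$ be a set of $k$ points that $N$ does not pierce. Then $|X\cap Q|<k_Q$ for every $Q$ in the table. We show that $X$ $(k/s^2)$-fills a punctured tuple of columns, which proves the theorem.

\medskip\noindent\textbf{Step 1: Many points of $X\cap A$ are near one hyperplane.}
Call $Z'\subseteq Z$ \emph{large} if $\rho(x)\in Z'$ for more than $dk/(d+1)$ points $x\in X$. Any $d+1$ large sets intersect. By Helly's theorem the convex hulls of all large sets have a common point, so $N$ contains such a point $z$. As $z\notin\conv X$, there is an affine function $h$, with no zero in $P$, that is positive on $X$ and negative at $z$. We also write $h$ for its zero hyperplane.

The set $\{z'\in Z:h(z')>0\}$ is not large, since its convex hull misses $z$. So $h$ separates $x$ from $\rho(x)$ for at least $k/(d+1)=4ck$ points $x\in X$. At most $ck$ of them lie in $E$. If one of them lies in $B_i$, then $h$ splits $B_i$, so at most $\kappa\cdot ck/\kappa=ck$ of them lie in the sets $B_i$. The others form a set $Y\subseteq X\cap A$ with $|Y|\ge2ck$.

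For $y\in Y$, let $\hat y$ be the point where the segment from $y$ to $\rho(y)$ crosses $h$. By convexity, $\hat y$ lies in the same cell of $\R$ as $y$, and $\hat y^\perp\in\Delta(y)$.

\medskip\noindent\textbf{Step 2: Choosing well-separated columns.}
We claim that there are points $y_1,\dots,y_m\in Y$, in distinct cells of $\R$, such that:
\begin{enumerate}
\item[(P1)] each column $V(y_i)$ contains at least $k/s^2$ points of $X$;
\item[(P2)] no hyperplane of $\reals^{d-1}$ meets $\Delta(y_i)$ for $d$ distinct indices $i$.
\end{enumerate}
Each cell holds fewer than $ck/m$ points of $Y$. Collecting whole cells greedily, we form $m$ subsets of $Y$, each of size between $ck/m$ and $2ck/m$, so that no cell contributes to two of them. Choose $y_i$ uniformly from the $i$-th subset, independently for different $i$.

The columns with fewer than $k/s^2$ points of $X$ hold at most $k/s$ points of $X$ in total. So (P1) fails with probability $O(m^2/s)$.

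Suppose that a hyperplane meets the containers of $d$ of the chosen points. Apply Lemma \ref{lem:extreme} to the vertices of these containers. Any one summand defines a hyperplane that still meets all $d$ containers, and that is spanned by $d-1$ of their vertices. These vertices belong to the containers of some $d-1$ of the $d$ points. Once those $d-1$ points are fixed, there are $O(1)$ such hyperplanes. Each meets the containers of $O(s^{1-1/(d-1)})$ columns, which hold $O(k/\log s)$ points of $X$ by the last row of the table. The remaining point is among these with probability $O(m/\log s)$. By the union bound, (P2) fails with probability $O(m^{d+1}/\log s)$.

For $s$ large in terms of $r$, the two probabilities sum to less than $1$. This proves the claim.

\medskip\noindent\textbf{Step 3: Finding a punctured tuple.}
The points $\hat y_1,\dots,\hat y_m$ lie in distinct cells of the arrangement that $\R$ cuts out on $h$. By (P2), no $d$ of their projections lie in a hyperplane of $\reals^{d-1}$, so their convex hull has full dimension in $h$. By Theorem \ref{thm:zone}, its relative boundary meets $O(r^{d-2}\log r)$ cells, which is less than $m$ for large $r$. So one of the points is not a vertex of the hull. By Carath\'eodory's theorem, there are distinct indices $i_0,\dots,i_d$ with
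\[
\hat y_{i_0}^\perp\in\conv\big(\hat y_{i_1}^\perp,\dots,\hat y_{i_d}^\perp\big).
\]
Move these $d+1$ points continuously to any positions in their containers $\Delta(y_{i_0}),\dots,\Delta(y_{i_d})$, staying inside the containers. By (P2), no $d$ of them ever lie in a hyperplane. So the first point stays in the interior of the simplex spanned by the others. Hence $\big(V(y_{i_0}),\dots,V(y_{i_d})\big)$ is punctured, and by (P1) the set $X$ $(k/s^2)$-fills it. This completes the proof of Theorem \ref{thm:hollow}. \qed

\section{Concluding remarks}\label{sec:final}

\begin{itemize}
\item \emph{In $\reals^3$ the proof gives $f_3(\eps)=O(1/\eps^{7/3+\gamma})$ for every $\gamma>0$.} Agarwal and Aronov \cite{AA} showed that $M$ cells in an arrangement of $r$ planes have $O(M^{2/3}r+r^2)$ faces. Use this in place of Theorem \ref{thm:cells}, with $a=9/4$ and $b=7/4$. Lemma \ref{lem:decomp}(ii) becomes $|E|=O(r^{-1/12})\,n$, and the exponents in the other three rows of the table are negative for every $\alpha>7/3$. Since $d-1+1/d=7/3$, Section \ref{sec:main} applies to all such $\alpha$.

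\item \emph{In the plane the proof gives Rubin's bound $f_2(\eps)=O(1/\eps^{3/2+\gamma})$ \cite{RubinPlane}.} Here Theorem \ref{thm:hollow} is immediate for every $\alpha>1$. Cut $P$ into $s$ vertical strips of nearly equal size, and recurse in each with threshold $k/4$. The cost is $O(s^{1-\alpha})F(P)(n/k)^\alpha$. A surviving set has at least $k/(4s)$ points in each of three strips, and these form a punctured triple. Section \ref{sec:tree} uses $d\ge3$ only to bound \eqref{eq:count} when $r=1/\beta$. For $d=2$ this case means $\beta\ge\eps^{1/2}$, and then $[0,n]^2$ contains only $O(\Lambda^2/\eps)$ grid points.

\item The argument unrolls into a recursive construction. It terminates, because every instance $(Q,k_Q)$ called from $(P,k)$ satisfies $(|Q|/k_Q)^\alpha\le\frac12(n/k)^\alpha$. We make no claim about its running time.

\item For $d\ge4$ the bottleneck is Theorem \ref{thm:hollow}. If it could be proved for all $\alpha>d-1+1/d$, then Section \ref{sec:main} would give $f_d(\eps)=O(1/\eps^{d-1+1/d+\gamma})$. We leave this open.
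\end{itemize}

\end{document}
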